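\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}

\title{Normed spaces without large almost equilateral sets and impossibility of dimension reduction for the simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $D>1$, and call a subset of a normed space $D$-equilateral if the ratio of any two of its nonzero distances is at most $D$. When $D>\sqrt2$, every $n$-dimensional normed space is known to have a $D$-equilateral subset whose size is exponential in $n$. We answer negatively the question whether this persists for every $D>1$: For all large $n$ there is an $n$-dimensional normed space in which every $1.0005$-equilateral set has at most $\exp(O(n^{4/5}(\log n)^2))$ points. Consequently, there are normed spaces of dimension $(\log N)^{5/4-o(1)}$ into which the $N$ vertices of a regular simplex do not embed with distortion $1.0005$, and on which no probability measure has exponentially concentrated pairwise distances.
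\end{abstract}

\maketitle

\section{Introduction}

Given $D\ge 1$, a subset $S$ of a normed space $(\X,\|\cdot\|_\X)$ is called $D$-equilateral if there is $d>0$ such that $d\le \|x-y\|_\X\le Dd$ for all distinct $x,y\in S$. Thus, $\X$ has such a subset of size $N$ exactly when the $N$ vertices of a regular simplex embed into $\X$ with distortion $D$. If $\dim \X=n$, then comparing volumes gives $|S|\le (2D+1)^n$. It also shows that a maximal $\frac12$-separated subset of the unit ball, which is $4$-equilateral, has at least $2^n$ points.

So, for large $D$ the maximal size of a $D$-equilateral set is exponential in the dimension, whatever the norm. Arias-de-Reyna, Ball and Villa~\cite{ABV98}, giving a new proof of a result of Bourgain, showed that this holds for every $D>\sqrt2$. The \emph{almost equilateral set problem} asks whether it holds for every $D>1$. That is, is there $c(D)>0$ such that every $n$-dimensional normed space has a $D$-equilateral subset of size $e^{c(D)n}$? See~\cite{ABV98} and the survey~\cite{Swa18} for background. To the best of our knowledge the problem has remained open, with no subexponential upper bound known for any $D>1$. Theorem~\ref{thm:main} answers it negatively.

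\begin{theorem}\label{thm:main}
For every sufficiently large $n\in\mathbb N$ there is an $n$-dimensional normed space $\X$ such that every $1.0005$-equilateral set $S\subset \X$ satisfies:\footnote{Logarithms are natural, $[m]=\{1,\ldots,m\}$, and $B_2^n$ is the Euclidean unit ball of $\R^n$. Both $A\lesssim B$ and $A=O(B)$ mean that $A\le CB$ for a universal constant $C$, and $o(\cdot)$ refers to $n\to\infty$. The numerical constants have not been optimized.}
\begin{equation}\label{eq:main}
|S|<\exp\big(5n^{\frac45}(\log n)^2\big).
\end{equation}
Furthermore, $\X$ is isometric to a subspace of $\ell_\infty^M$ for some integer $M$ with $\log M\lesssim n^{3/5}\log n$.
\end{theorem}

\subsection{Impossibility of dimension reduction for the simplex}
By the Johnson--Lindenstrauss lemma~\cite{JL84}, for every $D>1$ the regular simplex with $N$ vertices embeds with distortion $D$ into a Euclidean space whose dimension is at most a $D$-dependent multiple of $\log N$. For general Euclidean point sets the target cannot be replaced by an arbitrary norm of that dimension: $\ell_\infty$ fails by~\cite{LMN05}, and Naor and Ren~\cite{NR26} showed that $\ell_p$ fails for every $2<p<\infty$. The almost equilateral set problem asks whether every norm can serve at least for the simplex. By Theorem~\ref{thm:main}, for every large $N$ there is a normed space $\X$ that admits no embedding of this simplex with distortion $1.0005$, even though:
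\begin{equation*}
\dim \X\gtrsim \frac{(\log N)^{\frac54}}{(\log\log N)^{\frac52}}.
\end{equation*}

The classical spaces give no hint of this behavior. The vertices of the cube form an equilateral subset of $\ell_\infty^n$ of size $2^n$. If $\X$ has a $1$-symmetric basis, then random vectors with entries in $\{0,1\}$ give exponentially large almost equilateral sets; we recall spaces with such symmetries being treated in work of Bartal, Linial and Neiman. If $\X$ is uniformly convex, then the concentration theorem of Gromov and Milman~\cite{GM87} gives such sets, with constants that depend on the modulus of convexity. For an arbitrary norm, the theorem of Alon and Milman~\cite{AM83} supplies a subspace that is close to $\ell_2^k$ or $\ell_\infty^k$, with $\log k$ of order $\sqrt{\log n}$, and hence almost equilateral sets of superpolynomial size.

The exponential examples above, as well as the theorem of~\cite{ABV98}, come from sampling a measure under which the distance between two independent points is concentrated. Theorem~\ref{thm:main} limits this phenomenon. Every Borel probability measure $\nu$ on its space $\X$ satisfies:
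\begin{equation*}
\forall d>0,\qquad (\nu\otimes\nu)\big(\big\{(x,y):\ \|x-y\|_\X\notin[d,1.0005d]\big\}\big)\ge \exp\big(-11n^{\frac45}(\log n)^2\big).
\end{equation*}
Indeed, otherwise independent samples from $\nu$ would violate~\eqref{eq:main} with positive probability.

The counterexample can also be placed inside $\ell_p$. If $p\ge 10^4\log M$, then the norms of $\ell_p^M$ and $\ell_\infty^M$ differ by a factor of at most $M^{1/p}\le e^{0.0001}$. Hence, whenever $p$ exceeds a universal constant multiple of $n^{3/5}\log n$, there is an $n$-dimensional subspace of $\ell_p$ all of whose $1.0003$-equilateral subsets satisfy~\eqref{eq:main}. In particular, the exponential rate in the uniformly convex case must depend on the modulus of convexity.

\subsection{On the proof of Theorem~\ref{thm:main}}
Our starting point is the argument of Naor and Ren~\cite{NR26}, which builds on~\cite{LMN05}. They trade the target norm for a comparable $\ell_\infty^m$ norm, use concentration of measure on the Euclidean sphere to control each of the $m$ coordinates, and deduce from a union bound that the coordinates cannot separate typical antipodal points. We also work with a norm that is comparable to that of $\ell_\infty^m$, and control its coordinates by concentration. The obstacle is that the simplex has no concentration of its own, since every function on it with values in $[0,1]$ is $1$-Lipschitz.

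We therefore obtain concentration from the image of the embedding. Every large finite subset of a Euclidean ball has a large subset whose uniform measure has subgaussian tails in all directions (Lemma~\ref{lem:regular}). The extremal choice that produces it is in the spirit of the passage to spread families in~\cite{ALWZ21} and of the removal of dense caps in~\cite{AR15}. The resulting tails are too weak for a union bound over all $m$ coordinates, but they suffice for any polynomial number of them. We apply them in a random subspace of $\ell_\infty^m$, a classical source of examples~\cite{FJ80}. There they show that a typical pair in an almost equilateral set is separated only at coordinates where one point has a tall peak and the other is nearly zero.

Sets of this kind can be exponentially large, so we perturb the norm by one percent. Each coordinate $b$ receives its own random coloring of all the coordinates, and earns a bonus when many peaks can be paired off within the color classes. A single vector can arrange the bonus at only a few of its peaks. After conditioning on those, we find a pair whose difference does not earn it (Lemma~\ref{lem:short}). On the other hand, there are few color patterns, so the pigeonhole principle gives a pair whose difference does earn it (Lemma~\ref{lem:long}). These two distances differ by a definite amount.

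\section{Proof of Theorem~\ref{thm:main}}

Throughout, $n$ is larger than a suitable universal constant, and we use the following parameters:
\begin{equation*}
\begin{gathered}
L\eqdef\log n,\qquad m\eqdef\big\lceil e^{n^{1/5}L}\big\rceil,\qquad H\eqdef\log m,\qquad q\eqdef\big\lceil e^{L^2}\big\rceil,\\
s\eqdef\lceil n^{2/5}\rceil,\qquad \ell\eqdef\lceil n^{3/5}\rceil,\qquad \lambda\eqdef n^{4/5}L^2,\qquad \e\eqdef 10^{-5}.
\end{gathered}
\end{equation*}
Note that $n^{1/5}L\le H\le 2n^{1/5}L$, so $\lambda H/n\ge L^3$ and $\ell H\lesssim \lambda/L$.

For a nonempty finite $F\subset\R^n$, let $R(F)$ be the radius of the smallest Euclidean ball that contains $F$. We call the center of that ball the center of $F$. Given $\Lambda>0$, say that $F$ is \emph{$\Lambda$-regular} if the uniform probability measure $\mu$ on $F$ satisfies:
\begin{equation}\label{eq:regular}
\forall\, \varnothing\ne E\subset F,\qquad \mu(E)\le e^{-\Lambda\left(R(F)^2-R(E)^2\right)}.
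\end{equation}
The following lemma is our substitute for concentration on the sphere.

\begin{lemma}\label{lem:regular}
Every nonempty finite $S\subset\R^n$ has a $\Lambda$-regular subset $F$ with $|F|\ge e^{-\Lambda R(S)^2}|S|$. If $F$ is $\Lambda$-regular with center $c$, then for every $\tau>0$ and every nonzero $v\in\R^n$ we have:
\begin{equation}\label{eq:tails}
\mu\big(\langle v,x-c\rangle\ge\tau\big)\le e^{-\Lambda\tau^2/\|v\|_2^2}\qquad\text{and}\qquad \mu\big(\|x-c\|_2^2\le R(F)^2-\tau\big)\le e^{-\Lambda\tau}.
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ maximize $\log|F|-\Lambda R(F)^2$ among the nonempty subsets of $S$. Comparing $F$ with its subsets gives~\eqref{eq:regular}, and comparing it with $S$ gives the lower bound on $|F|$. The second estimate in~\eqref{eq:tails} is a special case of~\eqref{eq:regular}. For the first, we may assume that $\|v\|_2=1$. If $x\in F$ and $\langle v,x-c\rangle\ge\tau$, then $\|x-c-\tau v\|_2^2\le R(F)^2-\tau^2$, so~\eqref{eq:regular} applies again.
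\end{proof}

We next choose the coordinates. Given $g_1,\ldots,g_m\in\R^n$, write:
\begin{equation*}
\forall x\in\R^n,\ \forall i\in[m],\qquad x(i)\eqdef\frac{\langle g_i,x\rangle}{\sqrt{2H}}\qquad\text{and}\qquad \|x\|_G\eqdef\max_{i\in[m]}|x(i)|.
\end{equation*}

\begin{lemma}\label{lem:frame}
If $g_1,\ldots,g_m$ are independent standard Gaussian vectors in $\R^n$, then the following assertions hold with probability $1-o(1)$.
\begin{enumerate}[(i)]
\item\label{it:sum} $\|\sum_{i\in I}\sigma_ig_i\|_2\le3\sqrt{n|I|}$ for every $I\subset[m]$ with $|I|\le\ell$ and every $\sigma\in\{-1,1\}^I$.
\item\label{it:lower} $\|x\|_2\le2\|x\|_G$ for every $x\in\R^n$.
\item\label{it:wide} If $r=\lfloor m/n^2\rfloor$ and the pairwise Euclidean distances of $x_1,\ldots,x_r\in2B_2^n$ are at least $0.72$, then $\|x_k-x_l\|_G>1$ for some $k,l\in[r]$.
\item\label{it:few} If $2\le r\le n^2$ and the pairwise Euclidean distances of $x_1,\ldots,x_r\in2B_2^n$ are at most $0.75$, then at most $50rn^{4/5}$ indices $i\in[m]$ satisfy $\max_{k,l}|x_k(i)-x_l(i)|\ge0.8$.
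\end{enumerate}
\end{lemma}

\begin{proof}
We use standard facts about a standard Gaussian vector $g$; see~\cite{BLM13,Ver18}. If $f$ is $1$-Lipschitz, then $f(g)$ has variance at most $1$ and $\Pr[f(g)\ge\E f(g)+t]\le e^{-t^2/2}$ for $t>0$. Also, if the pairwise distances of $x_1,\ldots,x_r$ are at least $\rho$, then the Sudakov--Fernique comparison with independent Gaussians gives $\E\max_k\langle g,x_k\rangle\ge(1-o(1))\rho\sqrt{\log r}$ as $r\to\infty$.

For fixed $I$ and $\sigma$, the estimate in~\ref{it:sum} fails with probability at most $e^{-2n}$. There are $e^{O(\ell H)}=e^{o(n)}$ choices, so~\ref{it:sum} holds with probability $1-o(1)$. It implies that $\|x\|_G\le3\sqrt n\|x\|_2$ for all $x$. Fix a $(1/n)$-dense subset $\mathcal N$ of $2B_2^n$ with $|\mathcal N|\le(5n)^n\le e^{2nL}$. When~\ref{it:sum} holds, rounding a point of $2B_2^n$ to $\mathcal N$ changes each $x(i)$ by at most $3/\sqrt n$. It therefore suffices to prove slightly stronger forms of the other assertions for points of $\mathcal N$.

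If $x\in\mathcal N$ and $\|x\|_2\ge0.9$, then $\Pr[|x(i)|\ge0.6]\ge m^{-1/2}$ for each $i$, because $(0.6/0.9)^2<1/2$. So $\|x\|_G<0.6$ with probability at most $e^{-\sqrt m}$. A union bound over $\mathcal N$ proves~\ref{it:lower} for unit vectors, hence for all vectors.

For~\ref{it:wide}, fix $x_1,\ldots,x_r\in\mathcal N$ whose pairwise distances are at least $0.715$. The function $f(g)=\max_{k,l}\langle g,x_k-x_l\rangle$ is $4$-Lipschitz. As $\log r=(1-o(1))H$, its expectation is at least $(0.715\sqrt2-o(1))\sqrt{2H}$. Since $0.715\sqrt2>1.01$, Chebyshev's inequality shows that each $i$ satisfies $\max_{k,l}|x_k(i)-x_l(i)|\ge1.01$ with probability at least $1/2$. All $m$ indices fail with probability at most $2^{-m}$, while the number of tuples is at most $e^{2nLr}=e^{o(m)}$.

For~\ref{it:few}, fix $x_1,\ldots,x_r\in\mathcal N$ whose pairwise distances are at most $0.76$. Since $(0.79/0.76)^2>1.08$, each $i$ satisfies $\max_{k,l}|x_k(i)-x_l(i)|\ge0.79$ with probability at most $r^2m^{-1.08}\le m^{-1.07}$. The probability that at least $j$ indices do so is thus at most $m^{-0.07j}$. For $j\ge50rn^{4/5}$ this is at most $e^{-3.5rnL}$. We conclude by summing over the at most $e^{2rnL}$ tuples and over $r$.
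\end{proof}

Fix $g_1,\ldots,g_m$ as in Lemma~\ref{lem:frame}. Applying~\ref{it:few} to the two points $0$ and $0.75x/\|x\|_2$ gives:
\begin{equation}\label{eq:few peaks}
\forall x\in\R^n\setminus\{0\},\qquad \big|\big\{i\in[m]:\ |x(i)|\ge1.1\|x\|_2\big\}\big|\le100n^{4/5}.
\end{equation}
The next lemma is the coordinate-wise concentration estimate that drives the proof.

\begin{lemma}\label{lem:coordinates}
Suppose that $\Lambda\ge\lambda/L$ and that $F\subset\R^n$ is $\Lambda$-regular, with center $c$ and uniform measure $\mu$. Then, every $I\subset[m]$ with $1\le|I|\le\ell$ satisfies:
\begin{equation}\label{eq:coordinates}
\mu\Big(\min_{i\in I}|x(i)-c(i)|>\e\Big)\le\exp\Big(-\frac{\e^2\Lambda H}{5n}|I|\Big).
\end{equation}
\end{lemma}

\begin{proof}
On the event in question there is $\sigma\in\{-1,1\}^I$ such that $v=\sum_{i\in I}\sigma_ig_i$ satisfies $\langle v,x-c\rangle>\e|I|\sqrt{2H}$. By~\eqref{eq:tails} and Lemma~\ref{lem:frame}\ref{it:sum}, the left hand side of~\eqref{eq:coordinates} is at most $2^{|I|}\exp(-2\e^2\Lambda H|I|/(9n))$. This implies~\eqref{eq:coordinates} because $\Lambda H/n\ge L^2$.
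\end{proof}

The perturbation of $\|\cdot\|_G$ uses colorings $\chi_1,\ldots,\chi_m:[m]\to[q]$. For $T\subset[m]$ and $b\in[m]$, let $\Rep_b(T)$ be the set of those $i\in T$ for which $\chi_b(i)=\chi_b(j)$ for some $j\in T\setminus\{i\}$.

\begin{lemma}\label{lem:colors}
If the values $\{\chi_b(i)\}_{b,i\in[m]}$ are independent and uniform in $[q]$, then with probability $1-o(1)$ every $T\subset[m]$ with $|T|\le n^3$ satisfies:
\begin{equation}\label{eq:colors}
\sum_{b\in T}|\Rep_b(T)|\le\frac{8H}{L^2}|T|.
\end{equation}
\end{lemma}

\begin{proof}
Fix $T$ of size $k\ge1$, and reveal the $k^2$ values $\{\chi_b(i)\}_{b,i\in T}$ one at a time. Call a step a repetition if its value already appeared for the same $b$. Given the past, this has probability at most $k/q$. So there are at least $j$ repetitions with probability at most $(k^3/q)^j\le e^{-jL^2/2}$, which is at most $m^{-2k}$ when $j\ge4kH/L^2$. The left hand side of~\eqref{eq:colors} is at most twice the number of repetitions, and there are at most $m^k$ sets of size $k$. It remains to note that $\sum_{k\ge1}m^{-k}=o(1)$.
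\end{proof}

Fix colorings as in Lemma~\ref{lem:colors}. For $b\in[m]$, let $\mathcal W_b$ consist of all the unions of at most $s$ pairwise disjoint two-element subsets of $[m]$, on each of which $\chi_b$ is constant. The space $\X$ is $\R^n$ with the following norm:
\begin{equation}\label{eq:norm}
\|x\|_\X\eqdef\max_{b\in[m]}\max_{W\in\mathcal W_b}\Big(|x(b)|+\frac1{200s}\sum_{i\in W}|x(i)|\Big).
\end{equation}
This is indeed a norm, by Lemma~\ref{lem:frame}\ref{it:lower} and the following evident comparison:
\begin{equation}\label{eq:compare}
\forall x\in\R^n,\qquad\|x\|_G\le\|x\|_\X\le1.01\|x\|_G.
\end{equation}
It is the maximum of a symmetric family of at most $2m(2m+1)^{2s}$ linear functionals. Since $sH\lesssim n^{3/5}L$, this proves the last assertion of Theorem~\ref{thm:main}.

Suppose from now on, for the purpose of contradiction, that $S\subset\X$ is a finite $1.0005$-equilateral set with $|S|\ge e^{5\lambda}$. Rescale $S$ so that its diameter with respect to $\|\cdot\|_G$ equals $1$, and let $d$ be the smallest $\X$-distance between its distinct points. By~\eqref{eq:compare} we have $1/1.0005\le d\le1.01$, and therefore:
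\begin{equation}\label{eq:normalized}
\forall x,y\in S,\qquad x\ne y\implies0.98\le\|x-y\|_G\le1.
\end{equation}
Lemma~\ref{lem:frame}\ref{it:lower} gives $R(S)\le2$. So, by Lemma~\ref{lem:regular} there is a $\lambda$-regular $F\subset S$ with $|F|\ge e^\lambda$. Translate $S$ so that the center of $F$ is the origin, and let $\mu$ be the uniform measure on $F$. We claim that:
\begin{equation}\label{eq:radius}
R(F)\le0.51.
\end{equation}
Indeed, sample $r=\lfloor m/n^2\rfloor$ independent points from $\mu$. Since $m^2=e^{o(\lambda)}$, it follows from~\eqref{eq:tails} that with positive probability all of their squared norms exceed $R(F)^2-10^{-4}$, and all of their pairwise inner products are less than $10^{-4}$. If~\eqref{eq:radius} failed, then their squared distances would exceed $2\cdot0.51^2-4\cdot10^{-4}>0.72^2$. Lemma~\ref{lem:frame}\ref{it:wide} would then contradict~\eqref{eq:normalized}.

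For $x\in F$, list $[m]$ in decreasing order of $|x(i)|$, breaking ties by the index. Let $J(x)$ be the set of the first $\ell$ indices, and let $I(x)\in[m]^s$ be the ordered tuple of the first $s$ indices. The quantity $\min_{i\in J(x)}|x(i)|$ lies in $[0,3\sqrt n]$, which is covered by at most $n$ intervals of length $\e$. Hence, there is $\alpha\ge0$ for which:
\begin{equation}\label{eq:A}
A\eqdef\Big\{x\in F:\ \alpha\le\min_{i\in J(x)}|x(i)|\le\alpha+\e\Big\}\qquad\text{satisfies}\qquad\mu(A)\ge\frac1n.
\end{equation}
We first find a pair in $A$ whose difference gains little from the second term in~\eqref{eq:norm}.

\begin{lemma}\label{lem:short}
We have $\alpha\ge0.98-3\e$, and there are distinct $x,y\in A$ with $\|x-y\|_\X\le\alpha+3\e+0.00901$.
\end{lemma}

\begin{proof}
For $x\in A$, define:
\begin{equation*}
P(x)\eqdef\big\{i\in[m]:\ |x(i)|\ge0.6\big\}\qquad\text{and}\qquad U(x)\eqdef J(x)\cup\Big\{b\in P(x):\ \big|\Rep_b(P(x))\big|>\frac s{50}\Big\}.
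\end{equation*}
By~\eqref{eq:few peaks} and~\eqref{eq:radius} we have $|P(x)|\le100n^{4/5}$. So, by~\eqref{eq:colors} the second set in the definition of $U(x)$ has size $O(n/(sL))$, whence $|U(x)|\le2\ell$. There are thus $e^{O(\ell H)}=e^{O(\lambda/L)}$ possible values of $U(x)$. Let $U$ be the most common one, and apply Lemma~\ref{lem:regular} with $\Lambda=\lambda/L$ to $\{x\in A:\ U(x)=U\}$. We obtain a $(\lambda/L)$-regular set $F'\subset A$ on which $U(x)=U$, and which satisfies $\mu(F')\ge e^{-O(\lambda/L)}$. In particular, $|F'|\ge e^{\lambda/2}$.

Let $c$ be the center of $F'$. Every $x\in F'$ satisfies:
\begin{equation*}
\Big\|x-\frac c2\Big\|_2^2=\frac{\|x\|_2^2+\|x-c\|_2^2}2-\frac{\|c\|_2^2}4\le\frac{R(F)^2+R(F')^2}2-\frac{\|c\|_2^2}4.
\end{equation*}
The right hand side is therefore at least $R(F')^2$. Using~\eqref{eq:regular} for $F$, we get:
\begin{equation*}
\|c\|_2^2\le2\big(R(F)^2-R(F')^2\big)\le\frac2\lambda\log\frac1{\mu(F')}\lesssim\frac1L.
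\end{equation*}
Hence, by~\eqref{eq:few peaks} the set $Z\eqdef\{i\in[m]:\ |c(i)|>\e\}$ has at most $100n^{4/5}$ elements.

Set $r=n^2$, sample $x_1,\ldots,x_r$ independently and uniformly from $F'$, and write $y_k=x_k-c$. The following properties hold with probability $1-o(1)$.
\begin{enumerate}[(a)]
\item\label{it:a} The points $x_1,\ldots,x_r$ are distinct, and their pairwise Euclidean distances are at most $0.75$.
\item\label{it:b} $|y_k(i)|\le\e$ for every $k\in[r]$ and every $i\in U\cup Z$.
\item\label{it:c} For each $i\in[m]$, at most $H$ values of $k$ satisfy $|y_k(i)|>\e$.
\end{enumerate}
For~\ref{it:a}, distinctness holds because $r^2=o(|F'|)$. By~\eqref{eq:tails}, with probability $1-o(1)$ we have $\langle y_k,y_l\rangle\ge-0.01$ for all $k\ne l$, and then $\|y_k-y_l\|_2^2\le2\cdot0.51^2+0.02<0.75^2$. Next, Lemma~\ref{lem:coordinates} gives $\Pr[|y_k(i)|>\e]\le e^{-\e^2L^2/5}\le n^{-5}$ for each $i$ and $k$. So~\ref{it:b} fails with probability at most $r|U\cup Z|n^{-5}=o(1)$, and~\ref{it:c} fails with probability at most $m(rn^{-5})^H=o(1)$.

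Fix such a sample, and define:
\begin{equation*}
T\eqdef\Big\{i\in[m]:\ \max_{k,l\in[r]}|x_k(i)-x_l(i)|\ge0.8\Big\}\qquad\text{and}\qquad Q_k\eqdef\big\{i\in T:\ |y_k(i)|>\e\big\}.
\end{equation*}
By~\ref{it:a} and Lemma~\ref{lem:frame}\ref{it:few} we have $|T|\le50n^{14/5}$. Call an ordered pair $(k,l)$ of distinct indices bad if $Q_k\cap Q_l\ne\varnothing$, or if $Q_l\cap\Rep_b(T)\ne\varnothing$ for some $b\in Q_k$. By~\ref{it:c}, each element of $T$ lies in at most $H$ of the sets $Q_1,\ldots,Q_r$. So, the number of bad pairs is at most:
\begin{equation*}
H^2\Big(|T|+\sum_{b\in T}|\Rep_b(T)|\Big)\stackrel{\eqref{eq:colors}}{\lesssim}H^3|T|\lesssim n^{17/5}L^3=o(r^2).
\end{equation*}
We may therefore fix $k\ne l$ such that neither $(k,l)$ nor $(l,k)$ is bad. Write $u=x_k-x_l=y_k-y_l$, and let $V=\{i\in[m]:\ |u(i)|\ge0.8\}\subset T$.

Every $i\in V$ belongs to exactly one of $Q_k$ and $Q_l$. Suppose that $i\in V\cap Q_k$. Then $|y_l(i)|\le\e$, and $i\notin U\cup Z$ by~\ref{it:b}. Hence $|x_l(i)|\le2\e$, so $|x_k(i)|\ge0.8-2\e>0.6$. Also, $i\notin J(x_k)$ because $J(x_k)\subset U$, so $|x_k(i)|\le\alpha+\e$ by~\eqref{eq:A}. We have shown that:
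\begin{equation}\label{eq:private}
\forall i\in V\cap Q_k,\qquad i\in P(x_k)\setminus U\qquad\text{and}\qquad|u(i)|\le\alpha+3\e.
\end{equation}
The same holds with $l$ in place of $k$. Since $\|u\|_G\ge0.98$ by~\eqref{eq:normalized}, it follows that $\alpha+3\e\ge0.98$.

Let $b$ and $W\in\mathcal W_b$ attain the maximum in~\eqref{eq:norm} for $u$. Then $|u(b)|\ge0.98-0.01$, so $b\in V$, and by symmetry we may assume that $b\in Q_k$. Consider one of the pairs that make up $W$, and suppose that both of its elements lie in $V$. They then lie in $\Rep_b(T)$, so neither of them is in $Q_l$, as $(k,l)$ is not bad. By~\eqref{eq:private}, both of them lie in $P(x_k)$, and hence in $\Rep_b(P(x_k))$. But $b\in P(x_k)\setminus U(x_k)$, so $|\Rep_b(P(x_k))|\le s/50$, and there are at most $s/100$ such pairs. Each of them contributes at most $2$ to $\sum_{i\in W}|u(i)|$, while every other pair contributes at most $1.8$. Consequently:
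\begin{equation*}
\|u\|_\X\le\alpha+3\e+\frac1{200s}\Big(1.8s+0.2\cdot\frac s{100}\Big)=\alpha+3\e+0.00901.\qedhere
\end{equation*}
\end{proof}

We next find a pair in $A$ whose difference gains almost as much as possible from the second term in~\eqref{eq:norm}. This step works for arbitrary colorings.

\begin{lemma}\label{lem:long}
There are $x,y\in A$ with $\|x-y\|_\X\ge\alpha-\e+0.0096$.
\end{lemma}

\begin{proof}
For $x\in A$ and $y\in F$, say that $y$ obstructs $x$ if $|y(i)|>\e$ for at least $s/100$ of the entries $i$ of $I(x)$. Set $\gamma=\exp(-\e^2sL^3/2000)$. By Lemma~\ref{lem:coordinates} and a union bound over the subsets of these entries:
\begin{equation}\label{eq:obstruct}
\forall x\in A,\qquad\mu\big(\{y\in F:\ y\text{ obstructs }x\}\big)\le2^se^{-\e^2sL^3/500}\le\gamma^2.
\end{equation}
Let $B$ be the set of those $x\in F$ for which $\mu(\{y\in A:\ x\text{ obstructs }y\})>\gamma$. By~\eqref{eq:obstruct} and Markov's inequality, $\mu(B)\le\gamma$.

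For $b\in[m]$ and $\pi\in[q]^s$, applying $\chi_b$ to tuples entrywise, define:
\begin{equation*}
A_{b,\pi}\eqdef\big\{y\in A:\ |y(b)|\le\e\ \text{ and }\ \chi_b(I(y))=\pi\big\}.
\end{equation*}
Call $A_{b,\pi}$ thin if $\mu(A_{b,\pi})\le2\gamma$. Let $A'$ be obtained from $A$ by removing $B$ and all of the thin sets. Since $\log(mq^s)\lesssim sL^2$, we have:
\begin{equation*}
\mu(A')\ge\frac1n-\gamma-2\gamma mq^s\ge\frac1{2n}.
\end{equation*}
By the pigeonhole principle there is a tuple $I=(i_1,\ldots,i_s)$ such that $A''=\{x\in A':\ I(x)=I\}$ satisfies $\mu(A'')\ge m^{-s}/(2n)\ge e^{-O(n^{3/5}L)}$.

Fix any $x\in A''$. By Lemma~\ref{lem:coordinates}:
\begin{equation*}
\mu\Big(\Big\{x'\in F:\ \min_{b\in J(x)}|x'(b)|>\e\Big\}\Big)\le e^{-\e^2\ell L^3/5}<\mu(A'').
\end{equation*}
Hence, there are $x'\in A''$ and $b\in J(x)$ with $|x'(b)|\le\e$. Set $\pi=\chi_b(I)$. The set $A_{b,\pi}$ contains the point $x'\in A'$, so it is not thin. Since $x\notin B$, the points of $A$ that obstruct $x$ or are obstructed by $x$ have total measure at most $\gamma^2+\gamma\le2\gamma$. We can therefore choose $y\in A_{b,\pi}$ such that neither of $x,y$ obstructs the other.

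Write $I(y)=(j_1,\ldots,j_s)$ and $u=x-y$. Then $\chi_b(i_t)=\chi_b(j_t)$ for every $t\in[s]$, and the following set has at least $0.98s$ elements:
\begin{equation*}
K\eqdef\big\{t\in[s]:\ |y(i_t)|\le\e\ \text{ and }\ |x(j_t)|\le\e\big\}.
\end{equation*}
By~\eqref{eq:A}, the numbers $|x(b)|$, $|x(i_t)|$ and $|y(j_t)|$ are all at least $\alpha$, and $\alpha>\e$ by Lemma~\ref{lem:short}. So $i_t\ne j_{t'}$ for all $t,t'\in K$, which shows that $W=\bigcup_{t\in K}\{i_t,j_t\}$ belongs to $\mathcal W_b$. Moreover, $|u(i)|\ge\alpha-\e$ for every $i\in W\cup\{b\}$. Since $\alpha-\e\ge0.98-4\e$, we conclude that:
\begin{equation*}
\|u\|_\X\ge\alpha-\e+\frac{2\cdot0.98s}{200s}(\alpha-\e)\ge\alpha-\e+0.0096.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:short} and Lemma~\ref{lem:long}, two of the nonzero $\X$-distances in $S$ differ by at least $0.0096-0.00901-4\e=0.00055$. As $S$ is $1.0005$-equilateral, they differ by at most $0.0005d\le0.000505$. This contradiction proves~\eqref{eq:main}.
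\end{proof}

\section{On the critical distortion}

Let $D_*$ be the infimum of those $D>1$ for which there is $c>0$ such that every finite dimensional normed space $\X$ has a $D$-equilateral subset of size at least $e^{c\dim\X}$. The almost equilateral set problem asked whether $D_*=1$. By Theorem~\ref{thm:main} and~\cite{ABV98} we have:
\begin{equation*}
1.0005\le D_*\le\sqrt2.
\end{equation*}

\begin{problem}
Determine $D_*$. In particular, is $D_*=\sqrt2$?
\end{problem}

We do not know whether the exponent $4/5$ in Theorem~\ref{thm:main} can be lowered by another choice of norm. The following remark shows that it cannot be lowered by a better analysis of~\eqref{eq:norm}.

\begin{remark}
Fix $0<\eta<1/2$. With probability $1-o(1)$, the random space $\X$ has a $(1+O(\eta))$-equilateral subset of size at least $2^{k/2}$, where $k=\lfloor\eta^2n/(150H)\rfloor\gtrsim\eta^2n^{4/5}/\log n$.

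To see this, for $\sigma\in\{-1,1\}^k$ set $x_\sigma=\frac{\sqrt{2H}}n\sum_{i=1}^k\sigma_ig_i$, and put $\sigma_j=0$ for $k<j\le m$. Then:
\begin{equation*}
\forall j\in[m],\qquad x_\sigma(j)=\sigma_j\frac{\|g_j\|_2^2}n+\frac1n\Big\langle g_j,\sum_{i\in[k]\setminus\{j\}}\sigma_ig_i\Big\rangle.
\end{equation*}
The last sum has norm at most $3\sqrt{kn}$ with probability at least $1-e^{-2n}$. Given such a value of it, the last term exceeds $\eta/2$ in absolute value with probability at most $2m^{-2}$. Also, with probability $1-o(1)$ we have $|\|g_j\|_2^2/n-1|\le\eta/2$ for all $j\in[k]$. So, for each $\sigma$ we have $\max_j|x_\sigma(j)-\sigma_j|\le\eta$ with probability $1-o(1)$. By Markov's inequality, with probability $1-o(1)$ this holds for at least half of the sign vectors. Since $s\log k=o(k)$, we can greedily select $2^{k/2}$ of them whose pairwise Hamming distances are at least $s$.

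As $k^3=o(q)$ and $q^2=o(m)$, with probability $1-o(1)$ each of $\chi_1,\ldots,\chi_k$ is injective on $[k]$ and takes every color at least twice. View the right hand side of~\eqref{eq:norm} as a norm on $\R^m$. For distinct selected $\sigma,\sigma'$, the norm of $\sigma-\sigma'$ is then exactly $2.01$. Indeed, the maximum is attained at some $b\in[k]$ with $\sigma_b\ne\sigma'_b$; for such $b$, each monochromatic pair contains at most one nonzero entry, and $s$ disjoint pairs can be chosen to contain one. Consequently, $\|x_\sigma-x_{\sigma'}\|_\X$ is within $2.02\eta$ of $2.01$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AM83} N.~Alon and V.~D. Milman. Embedding of $\ell_\infty^k$ in finite-dimensional Banach spaces. \emph{Israel J. Math.}, 45:265--280, 1983.

\bibitem{ALWZ21} R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math. (2)}, 194:795--815, 2021.

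\bibitem{AR15} A.~Andoni and I.~Razenshteyn. Optimal data-dependent hashing for approximate near neighbors. In \emph{Proceedings of the 47th ACM Symposium on Theory of Computing}, pages 793--801, 2015.

\bibitem{ABV98} J.~Arias-de-Reyna, K.~Ball, and R.~Villa. Concentration of the distances in finite dimensional normed spaces. \emph{Mathematika}, 45:245--252, 1998.

\bibitem{BLM13} S.~Boucheron, G.~Lugosi, and P.~Massart. \emph{Concentration inequalities}. Oxford University Press, 2013.

\bibitem{FJ80} T.~Figiel and W.~B. Johnson. Large subspaces of $\ell_\infty^n$ and estimates of the Gordon--Lewis constant. \emph{Israel J. Math.}, 37:92--112, 1980.

\bibitem{GM87} M.~Gromov and V.~D. Milman. Generalization of the spherical isoperimetric inequality to uniformly convex Banach spaces. \emph{Compositio Math.}, 62:263--282, 1987.

\bibitem{JL84} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.}, 26:189--206, 1984.

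\bibitem{LMN05} J.~R. Lee, M.~Mendel, and A.~Naor. Metric structures in $L_1$: dimension, snowflakes, and average distortion. \emph{European J. Combin.}, 26:1180--1190, 2005.

\bibitem{NR26} A.~Naor and K.~Ren. A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction. arXiv:2609.01079, 2026.

\bibitem{Swa18} K.~J. Swanepoel. Combinatorial distance geometry in normed spaces. In \emph{New trends in intuitive geometry}, volume~27 of \emph{Bolyai Soc. Math. Stud.}, pages 407--458. Springer, 2018.

\bibitem{Ver18} R.~Vershynin. \emph{High-dimensional probability}. Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
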